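\documentclass[11pt, a4paper]{article}
\usepackage{amsmath, amsthm, amssymb}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Diff}{\mathrm{Diff}_+(S^1)}
\newcommand{\1}{{\bf 1}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\renewcommand{\phi}{\varphi}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{maindefinition}{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation}{Notation}

\title{Griess algebras, Casimir vectors and the number 196884}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The weight two part of a vertex operator algebra (VOA) with no weight one vectors is a commutative non-associative algebra, its Griess algebra. We show that, for a unitary VOA, the dimension of this algebra is bounded in terms of the central charge $c$ alone. No rationality, modular invariance or symmetry is assumed. For $c \leq 24$ the dimension is at most $196884$, so the Monster algebra is as large as possible. Our bound is also sharp for $c = 8$, $16$ and $\frac{47}{2}$. A VOA attaining it for $c=24$ has the character of the moonshine VOA and is generated by its Griess algebra. The bound comes from a new inequality for Griess algebras, which restricts the axial algebras that can embed in a unitary VOA. We also deduce that the order of the Miyamoto group is bounded in terms of $c$.
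\end{abstract}

\section{Introduction}

The Monster is the automorphism group of a commutative non-associative algebra of dimension $196884$. This algebra is the weight two part of the moonshine VOA $V^\natural$, which has central charge $24$ \cite{FLM}. More generally, if a VOA $V$ has $\dim V_0 = 1$ and $V_1 = 0$, then $V_2$ is a commutative algebra with an associating bilinear form, called the \emph{Griess algebra} of $V$.

Several classes of algebras have been abstracted from this situation, among them Majorana algebras \cite{Iv}, axial algebras \cite{HRS} and the code algebras of Castillo-Ramirez, M\textsuperscript{c}Inroy and Rehren \cite{CMR}. Their axioms keep only part of the structure. In particular, all that the Majorana axioms retain of positivity is a positive definite form and Norton's inequality $(a\cdot a, b \cdot b) \geq (a \cdot b, a\cdot b)$. As is pointed out in \cite{CMR} for code algebras, not all of the resulting algebras occur in the VOAs that they model. So one wants to know what else a VOA forces on its Griess algebra, and what singles out the Monster algebra. We answer these questions for the most basic invariant, the dimension.

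\begin{maindefinition}
A \emph{unitary OZ VOA} is a VOA $V = \bigoplus_{n \geq 0} V_n$ over $\RR$, with conformal vector $\omega \neq 0$, such that $V_0 = \RR\1$, $V_1 = 0$ and the invariant bilinear form with $(\1,\1) = 1$ is positive definite.
\end{maindefinition}

These are the compact real forms of the simple unitary VOAs with $V_1=0$ in the sense of \cite{CKLW, DL}. Our main result is the following.

\begin{maintheorem}\label{intro:bound}
Let $V$ be a unitary OZ VOA of central charge $c < \frac{1}{2}(55 - \sqrt{33}) = 24.62\ldots$. Then
\[
\dim V_2 \leq d(c) := \frac{c\,(70c^2 + 955c + 2388)}{2\,(c^2 - 55c + 748)}.
\]
The bound is attained for $c = \frac12$, $8$, $16$, $\frac{47}{2}$ and $24$. In particular, if $c \leq 24$, then $\dim V_2 \leq 196884$, and equality forces $c = 24$.
\end{maintheorem}

In the analogy between codes, lattices and VOAs, this corresponds to the theorem of Levenshtein \cite{Le} and Odlyzko and Sloane \cite{OS} that the Leech lattice has the largest kissing number in dimension $24$.

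The function $d(c)$ is due to Matsuo \cite{Ma1}, who obtained it as the exact dimension of $V_2$ when the automorphism group is large enough. H\"ohn \cite{Ho1} and Tuite \cite{Tu} derived it from related design conditions. Its role as an upper bound appears to be new, and we know of no earlier bound on $\dim V_2$ that assumes only unitarity. Other positivity bounds for VOAs were found by H\"ohn \cite{Ho2} and by Keller, Mathys and Zadeh \cite{KMZ}, but these rely on modular invariance.

In the case of equality, we can recover much of the structure of $V^\natural$. The Casimir vectors in the next statement are defined in Section \ref{sec:casimir}.

\begin{maintheorem}\label{intro:equality}
Let $V$ be a unitary OZ VOA with $c = 24$ and $\dim V_2 = 196884$. Then $\dim V_n = \dim V^\natural_n$ for all $n$, and $V$ is generated by $V_2$. Moreover, the Casimir vectors of weight at most $11$ are Virasoro descendants of the vacuum.
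\end{maintheorem}

The last property is the one from which Matsuo \cite{Ma1} derives Norton's trace formulae. We do not prove that $V \cong V^\natural$. That would include the unitary case of the uniqueness conjecture of \cite{FLM}, which is discussed in \cite{CC}.

Both theorems come from a companion to Norton's inequality, stated entirely in terms of the Griess algebra. Let $P$ be the orthogonal complement of $\omega$ in $V_2$, let $\pi \colon V_2 \to P$ be the orthogonal projection and let $a^1, \dots, a^p$ be an orthonormal basis of $P$. Put
\begin{equation}\label{FG}
F(c) := \frac{8(c^2 - 55c + 748)}{\Delta_0}, \qquad G(c) := \frac{c\,(5c^2 - 572c + 11220)}{2\Delta_2},
\end{equation}
where $\Delta_0 := (2c-1)(5c+22)(7c+68)$ and $\Delta_2 := (5c+44)(c+15)(35c-34)$.

\begin{maintheorem}\label{intro:inequality}
Let $V$ be a unitary OZ VOA with $1 \leq c \leq 40$. Then, for every real symmetric $p \times p$ matrix $S = (s_{ij})$,
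\[
F(c)\, (\Tr\, S)^2 + G(c)\, \Big\| \sum_{i,j} s_{ij}\, \pi(a^i \cdot a^j) \Big\|^2 \leq 4\, \Tr\, S^2 .
\]
\end{maintheorem}

For larger central charge this inequality no longer bounds the dimension, and we need a different method.

\begin{maintheorem}\label{intro:finite}
For every $c > 0$ there is a constant $B(c)$ such that $\dim V_2 \leq B(c)$ for every unitary OZ VOA $V$ of central charge at most $c$.
\end{maintheorem}

We first prove a linear energy bound for all of $V_2$, with an absolute constant. This allows us to pass to a limit and apply the theorem of Morinelli, Tanimoto and Weiner \cite{MTW} that conformal nets have the split property. The argument gives no explicit value for $B(c)$.

\begin{maincorollary}\label{intro:group}
The number of Ising vectors in a unitary OZ VOA of central charge at most $c$, and the order of the group generated by their Miyamoto involutions, are bounded in terms of $c$.
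\end{maincorollary}

Section \ref{sec:background} collects the facts we need about VOAs. In Section \ref{sec:casimir}, we study Casimir vectors and prove Theorems \ref{intro:bound}, \ref{intro:equality} and \ref{intro:inequality}. Theorem \ref{intro:finite} and Corollary \ref{intro:group} are proved in Section \ref{sec:general}. Section \ref{sec:examples} contains examples, including two code VOAs and an axial algebra excluded by our bound. The Gram matrix calculations are in Appendix \ref{sec:gram}.

\begin{notation}
From now on, $V$ is a unitary OZ VOA of central charge $c$. For $a \in V_h$, we write $Y(a,z) = \sum_n a_{(n)} z^{-n-1} = \sum_n a_n z^{-n-h}$. So $a_n$ lowers weights by $n$, and $L_n = \omega_n$.
\end{notation}

\section{Background}\label{sec:background}

\subsection{Modes}

The Griess algebra has product $a \cdot b := a_0 b$. For $a, b \in V_2$, we have $a_1 b = 0$ and $a_2 b = (a,b)\1$, and the adjoint of $a_n$ is $a_{-n}$. The product is commutative and the form associates with it. Also $\omega \cdot a = 2a$ and $(\omega, \omega) = \frac{c}{2}$.

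The commutator formula reads
\begin{equation}\label{comm}
[a_m, b_n] = (a_{(0)}b)_{m+n} + (m+1)(a \cdot b)_{m+n} + \tbinom{m+1}{3} (a,b)\, \delta_{m+n,0}.
\end{equation}
Skew-symmetry gives $a_{(0)}a = \frac12 L_{-1}(a \cdot a)$, and we obtain the special cases
\begin{align}
[a_m, a_n] &= \tfrac{m-n}{2} (a \cdot a)_{m+n} + \tbinom{m+1}{3} (a,a)\, \delta_{m+n,0}, \label{commaa} \\
[L_m, a_n] &= (m-n)\, a_{m+n} + \tbinom{m+1}{3} (\omega,a)\, \delta_{m+n,0}. \label{commLa}
\end{align}

A vector is \emph{quasi-primary} if it is killed by $L_1$, or equivalently if it is orthogonal to $L_{-1}V$. It is \emph{primary} if it is killed by every $L_n$ with $n \geq 1$. The primary vectors of weight two form the space $P$.

As the form is positive definite, there is an orthogonal decomposition $V = \bigoplus_m V^{[m]}$, where $V^{[m]}$ is the Virasoro submodule generated by the primary vectors of weight $m$. We write $U := V^{[0]}$ for the space of descendants of the vacuum.

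\subsection{Idempotents and subalgebras}

If $0 \neq e \in V_2$ and $e \cdot e = 2e$, then by \eqref{commaa} the modes of $e$ give a unitary representation of the Virasoro algebra of central charge $2(e,e)$. So $2(e,e) \geq \frac12$ by \cite{FQS}. In particular, $c \geq \frac12$. We call $e$ an \emph{Ising vector} if $2(e,e) = \frac12$.

\begin{lemma}\label{four}
For all $a \in V_2$, we have $\|a \cdot a\| \leq 4\|a\|^2$.
\end{lemma}
\begin{proof}
Let $\lambda > 0$ be the maximum of $(a \cdot a, a)$ on the unit sphere. A vector $a$ attaining it satisfies $a \cdot a = \lambda a$. Then $e = 2a/\lambda$ has $e \cdot e = 2e$, so $8/\lambda^2 \geq \frac12$ and $\lambda \leq 4$. By Banach's theorem \cite{Ba}, a symmetric trilinear form on a Euclidean space attains its norm on the diagonal. Hence $(a \cdot a, b) \leq 4 \|a\|^2 \|b\|$ for all $a$ and $b$.
\end{proof}

The next lemma allows our results to be applied to subalgebras.

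\begin{lemma}\label{subalgebra}
Let $A \neq 0$ be a subalgebra of $V_2$ with an identity $1_A$. Then $A$ lies in the Griess algebra of a unitary OZ VOA of central charge $8(1_A,1_A)$.
\end{lemma}
\begin{proof}
Put $e = 2 \cdot 1_A$ and $f = \omega - e$. Then $f \cdot f = 2f$ and $f \cdot A = 0$. By \eqref{commaa}, $\|f_{-1}a\|^2 = 2(a, f \cdot a) = 0$ for $a \in A$. So $A$ lies in the commutant $\ker f_{-1}$, which is a VOA with conformal vector $e$ \cite{FZ}.
\end{proof}

\section{Casimir vectors}\label{sec:casimir}

Fix a real symmetric $p \times p$ matrix $S = (s_{ij})$ and define
\[
\kappa_n := \sum_{i,j} s_{ij}\, a^i_{2-n}\, a^j \in V_n .
\]
Thus $\kappa_0 = (\Tr\, S)\1$, $\kappa_2 = \sum s_{ij}\, a^i \cdot a^j$, and $\kappa_n = 0$ for $n = 1$ and $n<0$. When $S$ is the identity matrix, these are the \emph{Casimir vectors}. They, and the first lemma below, go back to Matsuo \cite{Ma1}.

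\subsection{A sum rule}

\begin{lemma}\label{recursion}
For $m \geq 1$, we have $L_m \kappa_n = (m+n-2)\kappa_{n-m}$. If $n$ is odd, then $\kappa_n \in L_{-1}V$.
\end{lemma}
\begin{proof}
The first claim follows from \eqref{commLa}, as the $a^j$ are primary. For the second, skew-symmetry gives $a_{(k)}b \equiv -b_{(k)}a$ modulo $L_{-1}V$ for even $k$. Take $k = 3-n$ and use the symmetry of $S$.
\end{proof}

\begin{lemma}\label{norms}
There are real numbers $\alpha$ and $\beta$ such that, for all $k \geq 1$,
\[
\|\kappa_{k+2}\|^2 = \alpha + \beta k + \Big( \tbinom{k+1}{3} + \delta_{k,2} \Big) \Tr\, S^2 .
\]
Hence $\|\kappa_6\|^2 - 3\|\kappa_4\|^2 + 2\|\kappa_3\|^2 = 4\,\Tr\, S^2$.
\end{lemma}
\begin{proof}
For $a, b, a', b' \in P$,
\[
(a_{-k}b,\, a'_{-k}b') = (b,\, [a_k, a'_{-k}]\,b') + (a'_k b,\, a_k b').
\]
By \eqref{comm}, the first term is an affine function of $k$ plus $\binom{k+1}{3}(a,a')(b,b')$. The second is an inner product in $V_{2-k}$, so it equals $\delta_{k,2}(a',b)(a,b')$. Summing against two copies of $S$ gives the formula. Now combine the cases $k = 4, 2, 1$ with coefficients $1, -3, 2$. Both $\alpha$ and $\beta$ cancel, leaving $(10 - 3\cdot 2)\,\Tr\, S^2$.
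\end{proof}

Let $q_n$ be the orthogonal projection of $\kappa_n$ onto the quasi-primary vectors. By Lemma \ref{recursion}, $q_n = 0$ for odd $n$.

\begin{proposition}\label{sumrule}
We have $\|q_6\|^2 - \frac{2}{9}\|q_4\|^2 + \frac{1}{70}\|q_2\|^2 = 4\,\Tr\, S^2$.
\end{proposition}
\begin{proof}
For $n \geq 2$, the space $V_n$ is the orthogonal sum, over $2 \leq m \leq n$, of the images under $L_{-1}^{n-m}$ of the quasi-primary vectors of weight $m$. Let $v$ be such a vector and write $(x)_j = x(x+1)\cdots(x+j-1)$. Then $\|L_{-1}^j v\|^2 = j!\,(2m)_j \|v\|^2$, and Lemma \ref{recursion} gives $(L_{-1}^j v, \kappa_{m+j}) = (m)_j\, (v, q_m)$. So $q_m$ contributes
\[
\frac{(m)_j^2}{j!\,(2m)_j}\,\|q_m\|^2
\]
to $\|\kappa_{m+j}\|^2$. Therefore
\begin{gather*}
\|\kappa_3\|^2 = \|q_2\|^2, \qquad \|\kappa_4\|^2 = \tfrac{9}{10}\|q_2\|^2 + \|q_4\|^2, \\
\|\kappa_6\|^2 = \tfrac57\|q_2\|^2 + \tfrac{25}{9}\|q_4\|^2 + \|q_6\|^2 .
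\end{gather*}
Substitute these into Lemma \ref{norms}.
\end{proof}

\subsection{The Virasoro decomposition}

The sum rule has a negative term. We will see that the Virasoro algebra forces $q_6$ to be long enough to absorb it.

Let $u_m$ be the projection of $\kappa_m$ onto the primary vectors of weight $m$. Then $u_0 = (\Tr\, S)\1$, $u_2 = \pi(\kappa_2)$, and $u_m = 0$ for odd $m$. Suppose that $u$ is primary of weight $m$ and that $x = L_{-n_1} \cdots L_{-n_k}u$ has weight $n$, where all $n_i \geq 1$. By Lemma \ref{recursion},
\begin{equation}\label{pairing}
(x, \kappa_n) = \phi \cdot (u, u_m), \qquad \phi := \prod_{i=1}^k (n_i + N_i - 2),
\end{equation}
where $N_i = m + n_i + \dots + n_k$. So the component of $\kappa_n$ in $V^{[m]}$ lies in the Virasoro module generated by $u_m$, and is determined by $u_m$. In particular, $\kappa_n \in U$ for all $n \leq 6$ if and only if $u_2 = u_4 = u_6 = 0$.

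Write $q_n^{[m]}$ for the component of $q_n$ in $V^{[m]}$.

\begin{lemma}\label{table}
Suppose that $P \neq 0$. Then $c \geq \frac{34}{35}$, and if $c = \frac{34}{35}$, then $u_2 = 0$. Whenever $u_m \neq 0$, the ratio $\|q_n^{[m]}\|^2/\|u_m\|^2$ is given by Table $\ref{tab:norms}$.
\end{lemma}

\begin{table}[!htb]
\renewcommand{\arraystretch}{2.2}
\centering
\begin{tabular}{c||c|c|c}
 & $n=2$ & $n=4$ & $n=6$ \\ \hline \hline
$m=0$ & $\dfrac{8}{c}$ & $\dfrac{968}{5c(5c+22)}$ & $\dfrac{4(841c^2 + 177162c - 43384)}{63\,c\,\Delta_0}$ \\ \hline
$m=2$ & $1$ & $\dfrac{242}{5(5c+44)}$ & $\dfrac{4205c^2 + 1337966c - 650760}{126\,\Delta_2}$ \\ \hline
$m=4$ & $0$ & $1$ & $\dfrac{128}{9(c+24)}$ \\ \hline
$m=6$ & $0$ & $0$ & $1$
\end{tabular}
\caption{The ratios $\|q_n^{[m]}\|^2/\|u_m\|^2$.}\label{tab:norms}
\end{table}

\begin{proof}
Each entry is the squared length of the projection of $\kappa_n$ onto a space of dimension at most two. The calculation uses only \eqref{pairing} and the Virasoro relations, and is carried out in Appendix \ref{sec:gram}.
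\end{proof}

\begin{theorem}\label{identity}
Suppose that $P \neq 0$. Then
\[
4\,\Tr\, S^2 = F(c)\,(\Tr\, S)^2 + G(c)\,\|u_2\|^2 + \frac{2(40-c)}{9(c+24)}\,\|u_4\|^2 + \|u_6\|^2,
\]
where the term in $u_2$ is omitted if $c = \frac{34}{35}$.
\end{theorem}
\begin{proof}
We have $\|q_n\|^2 = \sum_m \|q_n^{[m]}\|^2$. So, by Proposition \ref{sumrule}, the coefficient of $\|u_m\|^2$ is the combination of the entries in row $m$ of Table \ref{tab:norms} with weights $\frac1{70}$, $-\frac29$ and $1$.

For $m = 0$, multiplying this combination by $315\,c\,\Delta_0$ gives
\begin{multline*}
36\,\Delta_0 - 13552(2c-1)(7c+68) + 20(841c^2 + 177162c - 43384) \\
= 2520\,c\,(c^2 - 55c + 748).
\end{multline*}
For $m = 2$, multiplying it by $630\,\Delta_2$ gives
\begin{multline*}
9\,\Delta_2 - 6776(c+15)(35c-34) + 5(4205c^2 + 1337966c - 650760) \\
= 315\,c\,(5c^2 - 572c + 11220).
\end{multline*}
These agree with \eqref{FG}. The rows $m = 4$ and $m = 6$ are immediate.
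\end{proof}

\begin{proof}[Proof of Theorem $\ref{intro:inequality}$]
There is nothing to prove if $P = 0$. Otherwise, the last two terms in Theorem \ref{identity} are non-negative for $c \leq 40$.
\end{proof}

\subsection{The bound and the case of equality}

For the rest of this section $S$ is the identity matrix, so that $\Tr\, S = \Tr\, S^2 = p$.

\begin{proof}[Proof of Theorem $\ref{intro:bound}$]
Expanding shows that
\[
d(c) - 1 = \frac{\Delta_0}{2(c^2 - 55c + 748)} .
\]
For $\frac12 \leq c < \frac12(55 - \sqrt{33})$, the numerator is non-negative and increasing, while the denominator is positive and decreasing. So $d$ is strictly increasing on this range and $d(c) \geq 1$. This deals with the case $p = 0$.

Let $p > 0$. Then $c \geq \frac{34}{35}$ by Lemma \ref{table}, and $F(c) > 0$. The quadratic $5c^2 - 572c + 11220$ is decreasing for $c \leq 25$ and takes the value $45$ at $c = 25$. So $G(c) > 0$ for $\frac{34}{35} < c \leq 25$. Hence every coefficient in Theorem \ref{identity} is positive, and $4p \geq F(c)\,p^2$. This gives
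\[
\dim V_2 = p + 1 \leq 4/F(c) + 1 = d(c),
\]
with equality if and only if $u_2 = u_4 = u_6 = 0$.

Finally, $d(24) = 196884$, and VOAs attaining the bound are listed in Table \ref{tab:examples}.
\end{proof}

We need two published results for the case of equality.

\begin{enumerate}
\item[(E1)] Every vector of weight at most $11$ in $V^\natural$ that is fixed by the Monster is a descendant of the vacuum \cite{HL, Ma1}.
\item[(E2)] If $P \neq 0$ and the Casimir vectors of weight at most $6$ lie in $U$, then the character $\sum_n \dim V_n\, q^{n - c/24}$ satisfies a third order linear differential equation. This equation has a regular singular point at $q = 0$ and depends only on $c$ \cite{Tu}. For $c = 24$, its indicial polynomial is $(x+1)(x^2 - \frac32 x + \frac{16}{31})$.
\end{enumerate}

\begin{proof}[Proof of Theorem $\ref{intro:equality}$]
By the previous proof, $u_2 = u_4 = u_6 = 0$, so $\kappa_n \in U$ for $n \leq 6$. The same holds for $V^\natural$. Hence the characters of $V$ and $V^\natural$ satisfy the same equation from (E2), and both begin with $q^{-1}$. The other two roots of the indicial polynomial are irrational, so the leading term determines the series and the characters are equal.

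The subalgebra generated by $V_2$ also satisfies the hypotheses of the theorem. It therefore has the same character as $V$, and so equals $V$.

By \eqref{pairing}, the length of the component of $\kappa_n$ in $U$ depends only on $n$, $c$ and $p$. So $\|\kappa_3\|$ and $\|\kappa_4\|$ take the same values for $V$ as for $V^\natural$. These two values determine $\alpha$ and $\beta$ in Lemma \ref{norms}, so the same is true of every $\|\kappa_n\|$. Consequently, the distance from $\kappa_n$ to $U$ is the same for $V$ as for $V^\natural$. The Casimir vectors of $V^\natural$ are fixed by the Monster, so by (E1) this distance is zero for $n \leq 11$.
\end{proof}

\section{Arbitrary central charge}\label{sec:general}

\subsection{Energy bounds}

Define
\[
M_h := \max\{ (v, a_0 v) : v \in V_h,\ a \in V_2,\ \|v\| = \|a\| = 1 \},
\]
with $M_1 := 0$. Note that $M_0 = 0$. Since $a_0$ is symmetric, its norm on $V_h$ is at most $M_h\|a\|$. We write $\|X\|_h$ for the norm of an operator $X$ on $V_h$.

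Let $a \in V_2$ be a unit vector and $n \geq 1$. By \eqref{commaa},
\begin{equation}\label{telescope}
\|a_{-n}v\|^2 = \|a_n v\|^2 + n\,(v, (a\cdot a)_0 v) + \tbinom{n+1}{3}\|v\|^2 .
\end{equation}
Since $\|a_n\|_h = \|a_{-n}\|_{h-n}$, Lemma \ref{four} gives
\begin{equation}\label{step}
\|a_{-n}\|_h^2 \leq \|a_{-n}\|_{h-n}^2 + 4nM_h + \tbinom{n+1}{3}.
\end{equation}
This is the recursion used for the Virasoro algebra by Goodman and Wallach \cite{GW}. For $n = 1$, it and its analogue for $\omega$ give
\begin{equation}\label{one}
\|a_{-1}\|_h^2 \leq 4(M_1 + \dots + M_h), \qquad \|L_{-1}\|_h^2 \leq h(h+1).
\end{equation}

\begin{lemma}\label{cubic}
We have $M_h \leq 4h^2(h+1)$.
\end{lemma}
\begin{proof}
Let $M = \max_{k \leq h} M_k$. By \eqref{commLa}, $2a_0 = L_1a_{-1} - a_{-1}L_1$. So \eqref{one} gives $M_k \leq \sqrt{h(h+1)}\,\sqrt{4hM}$ for all $k \leq h$. Hence $M^2 \leq 4h^2(h+1)M$.
\end{proof}

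We improve this to a linear bound by perturbing an extremal vector.

\begin{proposition}\label{linear}
We have $M_h \leq 90h$. Moreover, for all $a \in V_2$, $v \in V$ and $n \in \mathbb{Z}$,
\[
\|a_n v\| \leq 90\,(1+|n|)^{3/2}\, \|a\|\, \|(L_0+1)v\| .
\]
\end{proposition}
\begin{proof}
Fix $\delta > 0$ and let $\psi(k) = k + \delta k^4$. By Lemma \ref{cubic}, the ratio $M_k/\psi(k)$ attains a maximum $\lambda > 0$ at some $k = h \geq 2$. Put $M = M_h = \lambda\psi(h)$, and note that $M_k \leq M$ for $k \leq h$.

Choose unit vectors $a \in V_2$ and $v \in V_h$ with $a_0 v = Mv$. Define $x \in V_2$ by $(x,b) = (v, b_0v)$ for all $b \in V_2$. Then $\|x\| \leq M$ and $(x,a) = M$, so $x = Ma$. Also $(x, \omega) = h$. Polarising \eqref{telescope} for $n=1$ gives
\begin{equation}\label{polar}
(b_{-1}v, b'_{-1}v) - (b_1v, b'_1v) = (x, b \cdot b') \qquad \text{for all } b, b' \in V_2 .
\end{equation}

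By the choice of $\lambda$, the operator $H := \lambda\psi(L_0) - a_0$ is positive semi-definite on $V$. Let $b = \omega - ta$, where $t = \frac1{18}$, and let $b' = \frac12\, a \cdot b$. By \eqref{commaa} and \eqref{commLa}, $[a_0, b_{\mp1}] = \pm b'_{\mp1}$. Writing $D_+ = \psi(h+1) - \psi(h)$ and $D_- = \psi(h) - \psi(h-1)$, we get
\[
Hb_{-1}v = \lambda D_+ b_{-1}v - b'_{-1}v, \qquad Hb_1v = -\lambda D_- b_1 v + b'_1 v .
\]
So, by \eqref{polar},
\begin{align*}
0 &\leq (b_{-1}v, Hb_{-1}v) + (b_1v, Hb_1v) \\
&= \lambda D_+ (x, b\cdot b) + \lambda (D_+ - D_-)\|b_1v\|^2 - (x, b \cdot b').
\end{align*}
Here $(x, b\cdot b') = M(a \cdot b, b') = 2M\|b'\|^2 \geq 0$. Also $D_+ \geq 4\delta h^3$, so $D_+ - D_- = \delta(12h^2+2) \leq 4D_+/h$. Therefore
\[
0 \leq (x, b \cdot b) + \tfrac{4}{h}\|b_1v\|^2 .
\]
By Lemma \ref{four} and \eqref{one},
\[
(x, b \cdot b) \leq 2h - 4tM + 4t^2M, \qquad \|b_1v\|^2 \leq 2h^2 + 8t^2hM .
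\]
Thus $0 \leq 10h - (4t - 36t^2)M = 10h - M/9$. It follows that $\lambda \leq M/h \leq 90$. So $M_k \leq 90(k + \delta k^4)$ for all $k$ and all $\delta > 0$, which proves the first claim.

For a unit vector $a$ and $n \geq 1$, iterating \eqref{step} now gives
\[
\|a_{-n}\|_h^2 \leq \big(\tfrac hn + 1\big)(360nh + n^3) \leq 360\,n^3(h+1)^2 .
\]
The second claim follows, since $a_n$ is the adjoint of $a_{-n}$ and maps distinct weight spaces to orthogonal ones.
\end{proof}

\subsection{A limiting net}

We use three published results. Let $L_0 \geq 0$ be self-adjoint on a complex Hilbert space $\cH$, and let $\cH^\infty$ be its space of smooth vectors. Call a symmetric operator $X \colon \cH^\infty \to \cH^\infty$ \emph{tame} if $X$ and all its iterated commutators with $L_0$ are bounded relative to $L_0+1$.

\begin{enumerate}
\item[(N1)] A tame operator $X$ is essentially self-adjoint and $e^{itX}$ preserves $\cH^\infty$ \cite{TL}. If two tame operators commute on $\cH^\infty$, then so do the unitary groups that they generate \cite{DF}.
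\item[(N2)] A unitary positive energy representation of the Virasoro algebra, with scalar central charge and integral $L_0$-spectrum, integrates to a strongly continuous projective unitary representation $\rho$ of $\Diff$. The flow of a vector field $f$ is represented by $e^{itT(f)}$, where $T(f) = \sum_n \hat f(n)L_n$ \cite{GW, TL}.
\item[(N3)] Let $\cA$ be a diffeomorphism covariant conformal net on $S^1$, and let $I$ and $J$ be intervals with disjoint closures. Then $x \otimes y \mapsto xy$ extends to a normal isomorphism $\cA(I) \mathbin{\bar\otimes} \cA(J) \to \cA(I) \vee \cA(J)$ \cite{MTW}.
\end{enumerate}

None of these requires the eigenspaces of $L_0$ to be finite-dimensional. The construction of a net from fields with linear energy bounds is that of \cite{BS, CKLW}. The last step of the following proof is an instance of the principle that the split property implies compactness \cite{BDL}.

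\begin{proof}[Proof of Theorem $\ref{intro:finite}$]
Suppose that the theorem is false. Then there are unitary OZ VOAs $V^{(j)}$, of central charge at most $c$, such that $V^{(j)}$ contains $j$ orthonormal primary vectors $a^{1,j}, \dots, a^{j,j}$ of weight two.

\emph{Step 1: the limit.} Fix a non-principal ultrafilter. For each $h$, form the Hilbert space ultraproduct of the complexified spaces $V^{(j)}_h$, and take the direct sum over $h$. By Proposition \ref{linear}, the sequences $(L_n)_j$ and $(a^{k,j}_n)_j$ define operators $L_n$ and $a^k_n$ on this sum, for every $k \geq 1$. Let $\Omega = (\1)_j$. Let $\cH$ be the completion of the space generated from $\Omega$ by these operators. It is separable, and $\ker L_0 = \mathbb{C}\Omega$.

The following properties pass to the limit:
\begin{itemize}
\item the Virasoro relations and $[L_m, a^k_n] = (m-n)a^k_{m+n}$;
\item the adjoint relations and the bounds of Proposition \ref{linear};
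\item the fact, visible in \eqref{comm}, that for fixed $m+n$ each commutator $[a^k_m, a^l_n]$ is a polynomial in $m$ of degree at most three.
\end{itemize}

\emph{Step 2: the net.} For a real $f \in C^\infty(S^1)$, put $a^k(f) = \sum_n \hat f(n) a^k_n$. Commuting with $L_0$ differentiates $f$, so $a^k(f)$ and $T(f)$ are tame by the energy bounds. By the commutation relations above, any two of these operators whose test functions have disjoint supports commute on $\cH^\infty$.

Let $\cA(I)$ be the von Neumann algebra generated by all $e^{ia^k(f)}$ and $e^{iT(f)}$ with $f$ supported in the interval $I$. By (N1), the algebras of disjoint intervals commute. The vector $\Omega$ is cyclic for the algebra that they generate, by the definition of $\cH$ and a partition of unity.

Let $\rho$ be as in (N2) and regard $f$ as a vector field. Differentiating along flows, which generate $\Diff$, gives
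\[
\rho(\gamma)\, a^k(f)\, \rho(\gamma)^* = a^k(\gamma_* f),
\]
as in \cite[Section 6]{CKLW}. The same holds for $T(f)$ up to an additive constant, which vanishes when $\gamma$ is the identity on the support of $f$. Hence $\cA$ is a diffeomorphism covariant conformal net with vacuum $\Omega$.

\emph{Step 3: the contradiction.} Choose non-zero functions $f, g \geq 0$ supported in intervals $I$ and $J$ with disjoint closures. The sequences $a^k(f)\Omega$ and $a^k(g)\Omega$ are bounded and orthogonal, so they tend weakly to zero. Since $\sum_{n \geq 2}\binom{n+1}{3}z^n = z^2/(1-z)^4$, we have
\[
\langle a^k(f)\Omega,\, a^k(g)\Omega \rangle = \iint \frac{f(\theta)\,g(\theta')}{16\sin^4\frac{\theta-\theta'}{2}}\, \frac{d\theta}{2\pi}\frac{d\theta'}{2\pi} =: \eta > 0,
\]
independently of $k$.

Fix $0 < t < 1$, and let $x_k = e^{ita^k(f)}$ and $y_k = e^{ita^k(g)}$. By the energy bounds, $x_k\Omega = \Omega + it\,a^k(f)\Omega + O(t^2)$ uniformly in $k$, and similarly for $y_k$. Pass to a subsequence along which $x_k \to x \in \cA(I)$ and $y_k \to y \in \cA(J)$ weakly. Then $x\Omega$ and $y\Omega$ are both $\Omega + O(t^2)$, so
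\begin{equation}\label{covariance}
\langle (x_k - x)\Omega,\, (y_k - y)\Omega\rangle = t^2\eta + O(t^3),
\end{equation}
where the implied constant is independent of $k$ and $t$.

On the other hand, the bounded sequence $(x_k - x)^* \otimes (y_k - y)$ tends weakly to zero, as is seen by testing on product vectors. By (N3), so does $(x_k - x)^*(y_k - y)$. Hence the left-hand side of \eqref{covariance} tends to zero as $k \to \infty$. For small $t$, this is a contradiction.
\end{proof}

\begin{remark}
By Proposition \ref{linear}, (N1) and \cite[Theorem 8.1]{CKLW}, every unitary OZ VOA generated by its Griess algebra is strongly local. This applies in particular to the VOAs in Theorem \ref{intro:equality}. In \cite{CKLW}, the generators of weight two are assumed to be Virasoro vectors.
\end{remark}

\subsection{Miyamoto groups}

Each Ising vector $e$ defines an automorphism $\tau_e$ of $V$ of order at most two, its Miyamoto involution, and $g\tau_eg^{-1} = \tau_{ge}$ for every automorphism $g$ \cite{Mi1}. Distinct Ising vectors $e$ and $f$ satisfy $\|e-f\|^2 \geq \frac13$ \cite{Mi2}.

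\begin{proof}[Proof of Corollary $\ref{intro:group}$]
The set $X$ of Ising vectors is a uniformly separated subset of a sphere of radius $\frac12$ in a space of dimension at most $B(c)$. So $|X|$ is bounded in terms of $c$.

The group $\Gamma = \langle \tau_e : e \in X\rangle$ permutes $X$, and the kernel of this action is central. So $|\Gamma : Z(\Gamma)| \leq |X|!$, and by Schur's theorem $|\Gamma'|$ is bounded. Finally, $|\Gamma : \Gamma'| \leq 2^{|X|}$.
\end{proof}

\section{Examples}\label{sec:examples}

Table \ref{tab:examples} compares our bound with some known VOAs. For their unitarity, see \cite{CKLW, DL, Mi2}.

\begin{table}[!htb]
\renewcommand{\arraystretch}{1.4}
\centering
\begin{tabular}{c||c|c|c}
$c$ & $V$ & $\dim V_2$ & $\lfloor d(c) \rfloor$ \\ \hline \hline
$\frac12$ & $L(\frac12,0)$ & $1$ & $1$ \\ \hline
$4$ & $V_{H_8}$ & $22$ & $26$ \\ \hline
$8$ & $V_{\sqrt2E_8}^+$ & $156$ & $156$ \\ \hline
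$16$ & $V_{BW_{16}}^+$ & $2296$ & $2296$ \\ \hline
$\frac{47}{2}$ & commutant of an Ising vector in $V^\natural$ & $96256$ & $96256$ \\ \hline
$24$ & $V^\natural$ & $196884$ & $196884$
\end{tabular}
\caption{The bound for some unitary OZ VOAs.}\label{tab:examples}
\end{table}

\subsection{Hamming codes}

Let $C$ be an even binary linear code of length $n$ and minimum weight four, with $A_4$ words of weight four. Its code VOA has $c = n/2$ and $\dim V_2 = n + A_4$. For the extended Hamming code $H_8$, the Griess algebra is the $22$-dimensional code algebra $A_{H_8}$ of \cite{CMR}, which falls short of the bound. The extended Hamming code of length $16$ has $A_4 = 140$. So its code VOA has $\dim V_2 = 156 = d(8)$ and attains the bound.

\subsection{The affine plane of order three}

Let $A$ have a basis $e_x$ indexed by the nine points of the affine plane of order three. Set $e_x \cdot e_x = 2e_x$ and $(e_x,e_x) = \frac14$, and for each line $\{x,y,z\}$ set
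\[
e_x \cdot e_y = \tfrac14(e_x + e_y - e_z), \qquad (e_x,e_y) = \tfrac1{32}.
\]
This is an axial algebra of Jordan type $\frac14$ with a positive definite Frobenius form. Its identity is $1_A = \frac14\sum_x e_x$, and $8(1_A,1_A) = \frac94$. Since $d(\frac94) < 9$, Lemma \ref{subalgebra} and Theorem \ref{intro:bound} show that $A$ does not embed isometrically in the Griess algebra of any unitary OZ VOA. This configuration was first excluded by Matsuo \cite{Ma2}. Here it is excluded by its dimension alone.

\subsection{Central charge 24 and beyond}

Let $c = 24$, let $a \in P$ be a unit vector and let $R_a$ denote multiplication by $a$ on $V_2$. Take $S$ to be the matrix of $\pi R_a$ on $P$. Then $(u_2, a) = \Tr\, S^2$, so Theorem \ref{intro:inequality} gives $\Tr\, S^2 \leq 4/G(24) = 4619\frac13$. The row and column of $\omega$ contribute a further $\frac23$, so
\[
\Tr\, R_a^2 \leq 4620 .
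\]
By Norton's trace formula (see \cite{Ma1}), equality holds in the Monster algebra for every such $a$.

Some restriction on $c$ is needed in Theorem \ref{intro:bound}. Indeed, $V^\natural \otimes V^+_{\sqrt2E_8}$ has $c = 32$ and $\dim V_2 = 197040$, whereas $d(32) = 139504$. The reason is that $G(32) < 0$.

\appendix

\section{Appendix: Gram matrices}\label{sec:gram}

Here we prove Lemma \ref{table}. Let $u$ be a primary unit vector of weight $m$, and extend $\phi$ from \eqref{pairing} linearly. If $X$ spans the quasi-primary vectors of weight $n$ in the module generated by $u$, then the entry of Table \ref{tab:norms} is $\phi(X)^2/(X,X)$. If $X$ and $Y$ form a basis for them, then the entry is $N/D$, where
\begin{align*}
D &= (X,X)(Y,Y) - (X,Y)^2, \\
N &= \phi(X)^2(Y,Y) - 2\phi(X)\phi(Y)(X,Y) + \phi(Y)^2(X,X).
\end{align*}
We write $\equiv$ for congruence modulo $L_{-1}V$. Congruent vectors have the same inner product with any quasi-primary vector.

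\medskip\noindent
\emph{The one-dimensional cases.} These are given in Table \ref{tab:one}.

\begin{table}[!htb]
\renewcommand{\arraystretch}{1.5}
\centering
\begin{tabular}{c||c|c|c}
$(m,n)$ & $X$ & $\phi(X)$ & $(X,X)$ \\ \hline \hline
$(0,2)$ & $L_{-2}\1$ & $2$ & $c/2$ \\ \hline
$(0,4)$ & $(L_{-2}^2 - \frac35L_{-4})\1$ & $22/5$ & $c(5c+22)/10$ \\ \hline
$(2,4)$ & $(L_{-2} - \frac3{10}L_{-1}^2)u$ & $11/5$ & $(5c+44)/10$ \\ \hline
$(4,6)$ & $(L_{-2} - \frac16L_{-1}^2)u$ & $8/3$ & $(c+24)/2$
\end{tabular}
\caption{Quasi-primary vectors in the one-dimensional cases.}\label{tab:one}
\end{table}

\medskip\noindent
\emph{The case $(m,n) = (2,6)$.} The weight space is spanned by
\[
L_{-4}u, \quad L_{-3}L_{-1}u, \quad L_{-2}^2u, \quad L_{-2}L_{-1}^2u, \quad L_{-1}^4u,
\]
on which $\phi$ takes the values $8$, $14$, $24$, $36$, $120$. The inner products of $L_{-4}u$ with these five vectors are $5c+16$, $28$, $3c+48$, $72$, $240$. Those of $L_{-2}^2u$ with the first three are $3c+48$, $60$, $\frac12(c+16)(c+24)$.

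We have $L_{-3}L_{-1}u \equiv -2L_{-4}u$, $L_{-2}L_{-1}^2u \equiv 2L_{-4}u$ and $L_{-1}^4u \equiv 0$. So the quasi-primary vectors are spanned by
\begin{align*}
X &= (70L_{-3}L_{-1} - 28L_{-2}L_{-1}^2 + 3L_{-1}^4 - 56L_{-4})u \equiv -252L_{-4}u, \\
Y &= (10L_{-2}^2 - 15L_{-3}L_{-1} + 6L_{-4})u \equiv (10L_{-2}^2 + 36L_{-4})u .
\end{align*}
Then $\phi(X) = -116$, $\phi(Y) = 78$ and
\begin{gather*}
(X,X) = 2016(35c+29), \qquad (X,Y) = -3024(5c+13), \\
(Y,Y) = 50c^2 + 4340c + 18696 .
\end{gather*}
Hence $D = 20160\,\Delta_2$ and $N = 160(4205c^2 + 1337966c - 650760)$.

If $P \neq 0$, then $D \geq 0$, being a Gram determinant, and so $c \geq \frac{34}{35}$. Suppose that $u_2 \neq 0$ and take $u = u_2/\|u_2\|$. The Gram determinant of $X$, $Y$ and $\kappa_6$ is $D\|\kappa_6\|^2 - N\|u_2\|^2$, which must be non-negative. As $N > 0$ for $c \geq \frac{34}{35}$, we get $D > 0$. So $c > \frac{34}{35}$, and the entry is $N/D$.

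\medskip\noindent
\emph{The case $(m,n) = (0,6)$.} The weight space is spanned by
\[
L_{-6}\1, \quad L_{-4}L_{-2}\1, \quad L_{-3}^2\1, \quad L_{-2}^3\1,
\]
on which $\phi$ takes the values $10$, $16$, $28$, $48$. The inner products of $L_{-4}L_{-2}\1$ with these four vectors are $5c$, $\frac12c(5c+16)$, $14c$, $\frac32c(3c+16)$. Those of $L_{-2}^3\1$ are $24c$, $\frac32c(3c+16)$, $30c$, $\frac34c(c+8)(c+16)$.

We have $L_{-6}\1 \equiv 0$ and $L_{-3}^2\1 \equiv -2L_{-4}L_{-2}\1$. So the quasi-primary vectors are spanned by
\begin{align*}
X &= (35L_{-3}^2 - 56L_{-4}L_{-2} - 20L_{-6})\1 \equiv -126L_{-4}L_{-2}\1, \\
Y &= (35L_{-2}^3 - 63L_{-4}L_{-2} - 30L_{-6})\1 \equiv (35L_{-2}^3 - 63L_{-4}L_{-2})\1 .
\end{align*}
Then $\phi(X) = -116$, $\phi(Y) = 372$ and
\begin{gather*}
(X,X) = 252\,c\,(70c+29), \qquad (X,Y) = -23436\,c, \\
(Y,Y) = \tfrac{21}{4}\,c\,(175c^2 + 2310c + 5288).
\end{gather*}
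Hence $D = 231525\,c^2\Delta_0$, which is positive for $c \geq \frac{34}{35}$, and
\[
N = 14700\,c\,(841c^2 + 177162c - 43384).
\]
This gives the remaining entry and completes the proof. \qed

\begin{thebibliography}{99}

\bibitem{Ba} S.~Banach, \"Uber homogene Polynome in $(L^2)$, \emph{Studia Math.} \textbf{7} (1938), 36--44.

\bibitem{BDL} D.~Buchholz, C.~D'Antoni and R.~Longo, Nuclear maps and modular structures I, \emph{J. Funct. Anal.} \textbf{88} (1990), 233--250.

\bibitem{BS} D.~Buchholz and H.~Schulz-Mirbach, Haag duality in conformal quantum field theory, \emph{Rev. Math. Phys.} \textbf{2} (1990), 105--125.

\bibitem{CC} S.~Carpi and G.~Codogni, Vertex operator algebras, partition functions and Teichm\"uller modular forms, arXiv:2605.26972.

\bibitem{CKLW} S.~Carpi, Y.~Kawahigashi, R.~Longo and M.~Weiner, From vertex operator algebras to conformal nets and back, \emph{Mem. Amer. Math. Soc.} \textbf{254} (2018), no.~1213.

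\bibitem{CMR} A.~Castillo-Ramirez, J.~M\textsuperscript{c}Inroy and F.~Rehren, Code algebras, axial algebras and VOAs, \emph{J. Algebra} \textbf{518} (2019), 146--176.

\bibitem{DL} C.~Dong and X.~Lin, Unitary vertex operator algebras, \emph{J. Algebra} \textbf{397} (2014), 252--277.

\bibitem{DF} W.~Driessler and J.~Fr\"ohlich, The reconstruction of local observable algebras from the Euclidean Green's functions of relativistic quantum field theory, \emph{Ann. Inst. H. Poincar\'e Sect. A} \textbf{27} (1977), 221--236.

\bibitem{FLM} I.~Frenkel, J.~Lepowsky and A.~Meurman, \emph{Vertex Operator Algebras and the Monster}, Academic Press, 1988.

\bibitem{FZ} I.~Frenkel and Y.~Zhu, Vertex operator algebras associated to representations of affine and Virasoro algebras, \emph{Duke Math. J.} \textbf{66} (1992), 123--168.

\bibitem{FQS} D.~Friedan, Z.~Qiu and S.~Shenker, Details of the non-unitarity proof for highest weight representations of the Virasoro algebra, \emph{Comm. Math. Phys.} \textbf{107} (1986), 535--542.

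\bibitem{GW} R.~Goodman and N.~Wallach, Projective unitary positive-energy representations of $\mathrm{Diff}(S^1)$, \emph{J. Funct. Anal.} \textbf{63} (1985), 299--321.

\bibitem{HRS} J.~I.~Hall, F.~Rehren and S.~Shpectorov, Universal axial algebras and a theorem of Sakuma, \emph{J. Algebra} \textbf{421} (2015), 394--424.

\bibitem{HL} K.~Harada and M.-L.~Lang, Modular forms associated with the Monster module, in \emph{The Monster and Lie Algebras}, de Gruyter, 1998, 59--83.

\bibitem{Ho1} G.~H\"ohn, Conformal designs based on vertex operator algebras, \emph{Adv. Math.} \textbf{217} (2008), 2301--2335.

\bibitem{Ho2} G.~H\"ohn, The conformal packing problem, preprint, 2019.

\bibitem{Iv} A.~A.~Ivanov, \emph{The Monster Group and Majorana Involutions}, Cambridge University Press, 2009.

\bibitem{KMZ} C.~A.~Keller, G.~Mathys and I.~G.~Zadeh, Bootstrapping chiral CFTs at genus two, \emph{Adv. Theor. Math. Phys.} \textbf{22} (2018).

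\bibitem{Le} V.~I.~Levenshtein, On bounds for packings in $n$-dimensional Euclidean space, \emph{Soviet Math. Dokl.} \textbf{20} (1979), 417--421.

\bibitem{Ma1} A.~Matsuo, Norton's trace formulae for the Griess algebra of a vertex operator algebra with larger symmetry, \emph{Comm. Math. Phys.} \textbf{224} (2001), 565--591.

\bibitem{Ma2} A.~Matsuo, $3$-transposition groups of symplectic type and vertex operator algebras, \emph{J. Math. Soc. Japan} \textbf{57} (2005), 639--649.

\bibitem{Mi1} M.~Miyamoto, Griess algebras and conformal vectors in vertex operator algebras, \emph{J. Algebra} \textbf{179} (1996), 523--548.

\bibitem{Mi2} M.~Miyamoto, A new construction of the moonshine vertex operator algebra over the real number field, \emph{Ann. of Math.} \textbf{159} (2004), 535--596.

\bibitem{MTW} V.~Morinelli, Y.~Tanimoto and M.~Weiner, Conformal covariance and the split property, \emph{Comm. Math. Phys.} \textbf{357} (2018), 379--406.

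\bibitem{OS} A.~M.~Odlyzko and N.~J.~A.~Sloane, New bounds on the number of unit spheres that can touch a unit sphere in $n$ dimensions, \emph{J. Combin. Theory Ser. A} \textbf{26} (1979), 210--214.

\bibitem{TL} V.~Toledano Laredo, Integrating unitary representations of infinite-dimensional Lie groups, \emph{J. Funct. Anal.} \textbf{161} (1999), 478--508.

\bibitem{Tu} M.~P.~Tuite, Exceptional vertex operator algebras and the Virasoro algebra, \emph{Contemp. Math.} \textbf{497} (2009), 213--225.

\end{thebibliography}

\end{document}
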